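# Fixpoints of $\ell_p$-Contractions in Polynomial Time and with Near-Linearly Many Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $p\in(1,\infty)$, and let $f:[0,1]^d\to[0,1]^d$ be contracting, or merely nonexpansive, in the $\ell_p$-norm. We give a deterministic algorithm that finds an $\varepsilon$-approximate fixpoint of $f$ with $d\cdot\operatorname{polylog}(d/\varepsilon)$ queries and $\operatorname{poly}(d,\log\frac1\varepsilon)$ arithmetic operations. The algorithm of Haslebacher, Lill, Schnider, and Weber [FOCS'25] makes a number of queries that is quadratic in $d$, and it is not known to be time-efficient. Within this range of $p$, polynomial time was previously known only for even integers, by a result of Daskalakis, Farina, and Zhang.

All our queries lie on a grid with $O(\log\frac d\varepsilon)$ bits per coordinate.

The analysis rests on a smoothing theorem for random networks of nonlinear springs. It shows that piecewise polynomials can stand in for the gradient of $\|\cdot\|_p^p$, although this gradient has singularities at unknown locations.

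## 1 Introduction

A map from a metric space to itself is *$\lambda$-contracting*, for some $\lambda<1$, if it multiplies every distance by at most $\lambda$. On a complete space, such a map has exactly one fixpoint, and iterating the map converges to it [Ban22]. We study maps $f:[0,1]^d\to[0,1]^d$ that contract an $\ell_p$-norm. Given query access to $f$, we want a point $x$ with $\|f(x)-x\|_p\le\varepsilon$.

Iteration can take a number of steps proportional to $\frac1{1-\lambda}$. The goal is therefore an algorithm whose cost is polynomial in $d$, $\log\frac1\varepsilon$, and $\log\frac1{1-\lambda}$. For $p=2$, ellipsoid methods achieve this [STW93, HKS99].

For other norms, the first polynomial bounds counted only queries. Chen, Li, and Yannakakis [CLY25] showed that $O(d\log\frac1\varepsilon)$ queries suffice for $p=\infty$. Haslebacher, Lill, Schnider, and Weber [HLSW25] then proved the bound
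$$O\Big(d^2\Big(\log\frac1\varepsilon+\log\frac1{1-\lambda}\Big)\Big)$$
for every $p\in[1,\infty]$. Their algorithm repeatedly queries a generalized centerpoint of the remaining search space. They asked whether the dependence on $d$ can be made nearly linear, and whether the running time can be made polynomial.

The second question has since been answered in two cases. Daskalakis, Farina, and Zhang [DFZ26] gave a polynomial-time algorithm for even integers $p$. A polynomial-time algorithm for $p=\infty$ is due to OpenAI; see the exposition by Fearnley [Fea26]. To our knowledge, both questions have remained open for every $p\in(1,\infty)$ that is not an even integer, for instance $p=3$ and $p=\frac32$.

### 1.1 Results

We answer both questions with one algorithm, for every fixed $p\in(1,\infty)$. It is deterministic, and it finds an $\varepsilon$-approximate fixpoint of any $\ell_p$-nonexpansive map with
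$$O\Big(d\,\log^{c(p)}\frac d\varepsilon\Big)\ \text{ queries and }\ \operatorname{poly}\Big(d,\log\frac1\varepsilon\Big)\ \text{ arithmetic operations}$$
(Theorem 4.4). Here $c(p)=O(\max\{p,\frac1{p-1}\})$, and neither bound depends on $\lambda$.

The algorithm only queries points of a grid with $O(\log\frac d\varepsilon)$ bits per coordinate, and a variant of it runs in polynomial time on a Turing machine (Corollary 4.5). In [HLSW25], rounding to a grid was available only for $p\in\{1,\infty\}$.

Our main tool is a smoothing theorem for random *$\ell_p$-networks* (Theorem 3.8). These networks appear only in the analysis.

### 1.2 Proof Techniques

Let $g(x)=x-f(x)$. We start from the approach of [DFZ26]. Given a space of univariate test functions for each coordinate, a cutting-plane method finds a distribution $\mu$ such that $\mathbb E_{x\sim\mu}[g_i(x)P(x_i)]\approx0$ for every $i$ and every test function $P$.

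Let $x^\star$ be the fixpoint, and suppose the test functions include $x_i\mapsto\operatorname{sign}(x_i-x_i^\star)\,|x_i-x_i^\star|^{p-1}$. Then the contraction property forces $\mu$ to concentrate at $x^\star$. For even $p$, this function is a polynomial. For all other $p$, it has a singularity at the very point we are looking for.

We compute a sequence of distributions $\mu_1,\dots,\mu_k$, with $k$ logarithmic in $d/\varepsilon$. The test functions for $\mu_j$ are piecewise polynomials whose pieces shrink geometrically towards the quantiles of the earlier distributions. Each coordinate needs only polylogarithmically many test functions, which gives the query bound.

We do not show that these spaces approximate the singular function above. Instead, we apply the contraction property to many pairs of points, most of which are never queried. We pin the leaves of a tree to $x^\star$ and to independent samples from the distributions $\mu_j$. The edges are springs with energy proportional to the $p$-th power of their length, and the inner vertices settle in equilibrium. We then sum the contraction inequality over all edges. The terms of the inner vertices cancel, which bounds the total energy by a sum of terms $\langle g(\text{leaf}),\text{force at that leaf}\rangle$.

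The equilibrium is computed coordinate by coordinate. So the expected force at a leaf consists of $d$ univariate functions of the position of that leaf. If these are close to test functions, then the energy is tiny, and $\mu_k$ is concentrated at $x^\star$.

It remains to design a network whose expected forces are smooth. The force law is singular only for springs of length zero. We attach many weak springs that lead to samples from earlier rounds. Away from the earlier quantiles, they create enough tension to separate a given leaf from all other leaves by a small set of stretched springs. Moving the leaf then has the same effect as changing the stiffness of these springs. We choose the stiffnesses at random with a smooth density, and so the expected force is smooth.

### 1.3 Discussion

**Comparison to Haslebacher, Lill, Schnider, and Weber [HLSW25].** Their factor $d^2$ comes from centerpoints of depth $\frac1{d+1}$, and they show that this depth is tight for general measures. We do not use centerpoints. Our query bound is smaller than theirs whenever $\log\frac1\varepsilon\le d^{1/c(p)}$ and $d$ is large, which includes all inverse quasi-polynomial $\varepsilon$. For much smaller $\varepsilon$, their query bound remains better, and our gain lies in the running time.

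**Comparison to Daskalakis, Farina, and Zhang [DFZ26].** Lemma 4.2 is a quantitative form of their algorithm for separable test functions on the cube, which builds on the *ellipsoid against hope* method [PR08, FP24]. For even $p$, one application of that lemma already gives near-linearly many queries. Their result for even $p$ also covers general convex domains and is polynomial in $p$, whereas ours is restricted to the cube and to fixed $p$. Our contributions are the adaptive choice of test functions and the network analysis, which together handle all remaining $p\in(1,\infty)$.

**The Case $p=1$.** The exponent $c(p)$ is large, and it diverges as $p\to1$ and as $p\to\infty$. For $p=1$, the force of a spring does not depend on how far it is stretched, and our argument fails. We obtain nothing new in this case.

### 1.4 Further Related Work

**Other Algorithms.** Algorithms that are efficient in fixed dimension appear in [FGMS20, CLY26]. For $p=\infty$, the polynomial-time algorithm was preceded by subexponential [FH26] and quasi-polynomial [SF26] ones. Fan and Kim [FK26] solve ARRIVAL in polynomial time by using the structure of its particular $\ell_1$-contraction.

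**Classical Ingredients.** Lemma 2.2 is the standard fact that $\mathrm{id}-f$ is accretive [Kat67]. Our networks are monotone networks in the sense of Minty [Min60], and the summation in Lemma 3.2 is the one behind Tellegen's theorem. We also use a Whitney-type partition, a Peierls-type counting argument, and a change of variables in the style of the Kac–Rice formula. We prove what we need of each.

### 1.5 Overview and Organization

Section 2 fixes notation and recalls the cutting-plane method. Section 3 introduces $\ell_p$-networks and proves the smoothing theorem, with three auxiliary proofs deferred to Appendix A. Section 4 presents and analyzes the algorithm.

## 2 Preliminaries

Throughout, $p\in(1,\infty)$ is fixed, and hidden constants may depend on $p$. We write
$$\varphi(x)=\operatorname{sign}(x)|x|^{p-1},\qquad\psi=\varphi^{-1},\qquad\alpha=\min\Big\{p-1,\frac1{p-1}\Big\}.$$
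We apply $\varphi$ to vectors coordinatewise. Both $\varphi$ and $\psi$ are increasing and multiplicative. On bounded intervals, one of them is Lipschitz and the other is $\alpha$-Hölder.

**Definition 2.1.** A map $f:[0,1]^d\to[0,1]^d$ is *$\lambda$-contracting*, for $\lambda\in[0,1)$, if $\|f(x)-f(y)\|_p\le\lambda\|x-y\|_p$ for all $x,y$. It is *nonexpansive* if this holds with $\lambda=1$. A point $x$ is an *$\varepsilon$-approximate fixpoint* if $\|f(x)-x\|_p\le\varepsilon$.

We always write $g(x)=x-f(x)\in[-1,1]^d$. The grid $G^d_b$ consists of the points of $[0,1]^d$ whose coordinates are multiples of $2^{-b}$.

**Lemma 2.2.** *If $f$ is $\lambda$-contracting, then $\langle g(x)-g(y),\varphi(x-y)\rangle\ge(1-\lambda)\|x-y\|_p^p$ for all $x,y\in[0,1]^d$.*

*Proof.* We have $\langle x-y,\varphi(x-y)\rangle=\|x-y\|_p^p$. By Hölder's inequality, $\langle f(x)-f(y),\varphi(x-y)\rangle\le\|f(x)-f(y)\|_p\,\|x-y\|_p^{p-1}$. ∎

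**Theorem 2.3 (Vaidya [Vai96]).** *There is a deterministic algorithm that, given $r\in(0,\frac12)$ and a separation oracle for a closed convex set $\mathcal K\subseteq[-1,1]^D$, either finds a point of $\mathcal K$ or correctly reports that $\mathcal K$ contains no Euclidean ball of radius $r$. It uses $O(D\log\frac Dr)$ oracle calls and $\operatorname{poly}(D,\log\frac1r)$ arithmetic operations.*

The ellipsoid method solves the same problem in oracle-polynomial time on a Turing machine [GLS88, Theorem 3.2.1].

All our constructions depend on an integer $N$, which we assume to be sufficiently large in terms of $p$. We set
$$L=2N+1,\qquad k=3N+1,\qquad B=N^{\lceil5/\alpha\rceil},\qquad R=N^5B^2 .$$
Note that $B\ge N^5$ and $B^{p-1}\ge N^5$. In particular, $LB^{1-p}\le\frac12$.

## 3 $\ell_p$-Networks and the Smoothing Theorem

### 3.1 $\ell_p$-Networks

**Definition 3.1 ($\ell_p$-Network).** An *$\ell_p$-network* is a finite tree in which every edge $e$ has a *compliance* $c_e>0$. Its leaves are called *terminals*, and its other vertices are called *hubs*. Given positions $y_t\in\mathbb R^d$ for the terminals, the *equilibrium* places the hubs so as to minimize the energy
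$$\mathcal E=\sum_{e=\{v,w\}}c_e^{1-p}\,\|y_v-y_w\|_p^p .$$
The *force* along a directed edge $e=(v,w)$ is $J_e=\varphi\big((y_v-y_w)/c_e\big)$. We write $\Phi_t$ for the force along the edge leaving the terminal $t$.

The energy is strictly convex and coercive in the hub positions. Hence the equilibrium exists, is unique, and depends continuously on the data. It is characterized by *balance*: the forces along the edges leaving any hub sum to zero.

The energy is also a sum over coordinates. So the $i$-th coordinates of the equilibrium and of the forces depend only on the compliances and the $i$-th coordinates of the terminals. Finally, if all terminals lie in $[0,1]^d$, then so do all hubs, because clipping coordinates to $[0,1]$ does not increase the energy.

**Lemma 3.2 (Network Inequality).** *Let $f$ be $\lambda$-contracting. For every $\ell_p$-network with terminals in $[0,1]^d$, the equilibrium satisfies*
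$$(1-\lambda)\,\mathcal E\le\sum_{\text{terminals }t}\langle g(y_t),\Phi_t\rangle .$$

*Proof.* By balance, the right-hand side equals $\sum_v\sum_{w\sim v}\langle g(y_v),J_{(v,w)}\rangle$, where $v$ ranges over all vertices. Grouping the terms by edges gives
$$\sum_{e=\{v,w\}}c_e^{1-p}\,\langle g(y_v)-g(y_w),\varphi(y_v-y_w)\rangle .$$
Now apply Lemma 2.2 to each edge. ∎

### 3.2 A Random Network and Its Properties

**Definition 3.3 (The Network $T$).** A *strand of depth $s<k$* is a path $v_0,v_1,\dots,v_{L+1}$, where $v_0$ is a terminal, $v_1,\dots,v_L$ are hubs, and $v_{L+1}$ is called the *port*. A *strand of depth $k$* is a single edge from a terminal to a port.

The tree $T$ has one strand of depth $0$, whose port is an additional terminal $t^\star$. Every hub of a strand of depth $s$ is the port of exactly one strand of depth $s+1$. Edges, hubs, and terminals other than $t^\star$ inherit the depth of their strand.

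An edge $e$ of depth $s(e)$ has compliance $c_e=B^{s(e)}\xi_e$. The $\xi_e$ are independent, with density $\varrho$ proportional to $(\xi-1)^{N+1}(2-\xi)^{N+1}$ on $[1,2]$ and zero elsewhere.

Every hub of $T$ has degree three, and there are $L^s$ terminals of depth $s$. The density $\varrho$ is $N$ times continuously differentiable on $\mathbb R$. Its maximum is $(2N+3)\binom{2N+2}{N+1}4^{-N-1}\le2N+3$.

Markov's inequality for polynomials states that $\|P'\|_\infty\le2n^2\|P\|_\infty$ on a unit interval if $P$ has degree at most $n$. With $M=4(2N+3)^3$, it gives
$$\Big|\frac{d^j}{d\xi^j}\big(\xi^b\varrho(\xi)\big)\Big|\le M^j\,\xi^b\,\mathbf 1_{[1,2]}(\xi)\qquad\text{for }b\in\{0,1\}\text{ and }1\le j\le N.\tag{1}$$

For the rest of Section 3, all positions are one-dimensional. The *stretch* of a directed edge $e=(v,w)$ is $\sigma_e=(y_v-y_w)/\xi_e$, so that
$$J_e=\varphi\big(\sigma_e/B^{s(e)}\big).$$

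Let $T_e$ consist of $e$ and the component of $T-e$ that contains $w$. We write $S_e(x)$ for the stretch of $e$ in the equilibrium of $T_e$ when $v$ is treated as a terminal at position $x$. The function $S_e$ depends only on the data in $T_e$. By uniqueness, the equilibrium of $T$ satisfies $\sigma_e=S_e(y_v)$.

The next three lemmas are proved in Appendix A.

**Lemma 3.4.** *Every function $S_e$ is nondecreasing and $1$-Lipschitz.*

The second lemma says that a strand is unlikely to be slack when it is held far from its terminal, no matter what is attached to it.

**Lemma 3.5.** *Let $e$ be an edge of a strand, directed towards the terminal of that strand, and let $a$ be the position of this terminal. Fix all terminal positions and all compliances outside the strand. If $\delta>0$ and $|x-a|\ge B\delta$, then $\Pr[\,|S_e(x)|\le\delta\,]\le\frac1{16}$.*

Now fix a terminal $t$ of depth $s\le N$ and a threshold $\delta>0$, and direct all edges away from $t$. Call an edge *short* if $|\sigma_e|\le\delta$. The *cluster* $K$ is the set of hubs that are joined to $t$ by a path of short edges. It is determined by the forces alone.

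Call a set $A$ of hubs *rooted* if $A\cup\{t\}$ is connected. Exactly $|A|+1$ edges leave $A\cup\{t\}$. The number of rooted sets of size $n$ is at most the $n$-th Catalan number, and hence at most $4^n$.

**Lemma 3.6.** *Place $t$ at $x$, and place the other terminals at random, independently of each other and of the compliances. Let $\delta'=(\psi(2)B+2N)\delta$. Suppose that each terminal of depth greater than $s$ has distance less than $B\delta'$ from $x$ with probability at most $\frac1{16}$. Then $\Pr[\,|K|>2N\,]\le2^{-N}$.*

### 3.3 Smoothness of the Expected Force

We keep the terminal $t$ of depth $s\le N$, and we write $\hat\Phi_t=B^{s(p-1)}\Phi_t$ for its normalized force. If $e$ is the edge leaving $t$, then $\hat\Phi_t=\varphi(S_e(y_t))$. When all terminals lie in $[0,1]$, we have $|\hat\Phi_t|\le1$.

Every path from $t$ to another terminal contains at least $L$ hubs. Indeed, either it passes through all hubs of some strand, or it contains a hub of each depth $s,\dots,k-1$, and $k-s\ge L$. So a rooted set of at most $2N$ hubs is adjacent to no terminal other than $t$. We now show that each such set makes a smooth contribution to the expected force.

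**Lemma 3.7.** *Fix positions in $[0,1]$ for all terminals except $t$, and let $A$ be a rooted set with $|A|\le2N$. With $t$ placed at $x\in[0,1]$, let*
$$F_A(x)=\mathbb E\big[\hat\Phi_t\cdot\mathbf 1\{K=A\text{ and no force vanishes}\}\big].$$
*For every interval $I\subseteq[0,1]$, there is a polynomial $P_A$ of degree less than $N$ with $|F_A-P_A|\le(LM|I|/\delta)^N$ on $I$. Its coefficients are bounded measurable functions of the fixed positions.*

*Proof.* We first change variables from the compliances to the forces and hub positions. Let $E$ and $H$ be the sets of edges and hubs, and let $\nabla$ be the signed $E\times H$ incidence matrix. It has full column rank. The balanced force vectors form the space $\ker\nabla^\top$, which has dimension $|E|-|H|$. Let the columns of a matrix $Z$ be a basis of this space.

For a balanced $J$ without zero entries and for $y\in\mathbb R^H$, define
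$$\sigma_e=B^{s(e)}\psi(J_e)\qquad\text{and}\qquad\xi_e=\frac{y_v-y_w}{\sigma_e}\qquad\text{for }e=(v,w).$$
If all $\xi_e$ are positive, then $y$ is the equilibrium for $\xi$, and $J$ is its force vector. Hence $(J,y)\mapsto\xi$ is a smooth bijection from the open set on which $\xi$ is positive onto the set of positive $\xi$ for which no force vanishes.

Let $\Lambda$ be the diagonal matrix with the positive entries $\xi_e\cdot d\sigma_e/dJ_e$. The Jacobian matrix of our map is $\operatorname{diag}(\sigma)^{-1}[\,-\Lambda Z\mid\nabla\,]$. Since $Z^\top\nabla=0$, multiplying the bracket from the left by the constant invertible matrix $[\,Z\mid\nabla\,]^\top$ gives a block triangular matrix with diagonal blocks $-Z^\top\Lambda Z$ and $\nabla^\top\nabla$. By the Cauchy–Binet formula, the absolute value of the Jacobian determinant is therefore
$$\text{const}\cdot\frac{\det(Z^\top\Lambda Z)}{\prod_e|\sigma_e|}=\sum_{Y\subseteq E}\gamma_Y(J)\prod_{e\in Y}\xi_e .$$
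Here the coefficients $\gamma_Y(J)$ are nonnegative and do not depend on any positions.

Consequently, if the $\xi_e$ are independent with *any* densities $\varrho_e$ supported on $[1,2]$, then every bounded measurable function $h$ satisfies
$$\mathbb E\big[h(J)\,\mathbf 1\{\text{no force vanishes}\}\big]=\iint h(J)\sum_{Y\subseteq E}\gamma_Y(J)\prod_{e\in E}\xi_e^{[e\in Y]}\varrho_e(\xi_e)\;dy\,dJ,\tag{2}$$
where $[e\in Y]\in\{0,1\}$ indicates membership. Taking $\varrho_e=\varrho$ and $h=\hat\Phi_t\cdot\mathbf 1\{K=A,\ |\hat\Phi_t|\le1\}$, which is a function of $J$ alone, gives $F_A(x)$.

In this integral, substitute $y_v=y'_v+x$ for all $v\in A$. Then $\xi_e$ depends on $x$ only if $e$ leaves $A\cup\{t\}$. There are at most $L$ such edges, and each of them ends in a hub outside $A$. Wherever $h(J)\ne0$, these edges are therefore not short. So each of their values $\xi_e$ is an affine function of $x$ whose slope $1/\sigma_e$ is at most $1/\delta$ in absolute value.

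It follows that the integrand is $N$ times continuously differentiable in $x$. For $n\le N$, the product rule writes its $n$-th derivative as a sum of at most $L^n$ terms, indexed by sequences of $n$ edges leaving $A\cup\{t\}$.

Fix one such sequence. By (1), its term is bounded in absolute value by $(M/\delta)^n$ times the integrand of (2) with $h=1$, where $\varrho_e$ is the uniform density on $[1,2]$ for the edges in the sequence and $\varrho_e=\varrho$ for all other edges. By (2), that integrand has integral at most $1$. Thus, for every $x\in I$, the absolute value of the $n$-th derivative has integral at most $(LM/\delta)^n$.

Finally, expand the integrand around an endpoint of $I$, using Taylor's formula to degree $N-1$ with integral remainder. Integrating the polynomial part gives $P_A$, and its coefficients are bounded by the estimates for $n<N$. By Fubini's theorem and the estimate for $n=N$, the remainder contributes at most $(LM|I|/\delta)^N$. ∎

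**Theorem 3.8 (Smoothing Theorem).** *Let $t$ be a terminal of depth $s\le N$. Place the other terminals at random in $[0,1]$, independently of each other and of the compliances. Let $F(x)$ be the expectation of $\hat\Phi_t$ when $t$ is placed at $x$.*

*Let $I\subseteq[0,1]$ be an interval of positive length. Suppose that each terminal of depth greater than $s$ has distance less than $R|I|$ from $I$ with probability at most $\frac1{16}$. Then there is a polynomial $P$ of degree less than $N$ with $|F-P|\le2^{1-N}$ on $I$.*

*Proof.* We first prove the statement when the position of each other terminal has a density. In this case, we only assume the hypothesis with $R/2$ in place of $R$.

For fixed $x$, almost surely no force vanishes. To see this, fix the compliances and an edge $e$. We have $J_e=0$ exactly when the two components of $T-e$, each in its own equilibrium, put the two ends of $e$ at the same position. Translating all terminals of the component that does not contain $t$ translates its equilibrium. So $J_e=0$ holds for exactly one such translation, and hence only on a null set of terminal positions.

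Set $\delta=64LM|I|$. Then $B\delta'=O(N^4B^2)|I|\le R|I|/2$, so Lemma 3.6 applies to every $x\in I$. Since $|\hat\Phi_t|\le1$, we get
$$\Big|F(x)-\sum_{|A|\le2N}\mathbb E\,F_A(x)\Big|\le2^{-N}\qquad\text{for all }x\in I,$$
where the expectation is over the other terminals. There are at most $2\cdot16^N$ rooted sets in the sum. By Lemma 3.7, each $F_A$ is within $64^{-N}$ of $P_A$ on $I$. So $P=\sum_A\mathbb E\,P_A$ has the required property.

In the general case, replace each random position $a$ by $(1-\tau)a+\tau U$, with a fresh uniform variable $U\in[0,1]$. For small $\tau>0$, we are in the first case. The force is a continuous function on a compact set of data, so the resulting functions converge uniformly to $F$ as $\tau\to0$. The conclusion follows, because the distance to the space of polynomials of degree less than $N$ is continuous in the supremum norm. ∎

## 4 Finding Fixpoints of $\ell_p$-Contraction Maps

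From now on, we also assume that $N\ge\log_2d$, and we write $n_0=\lceil N/\alpha\rceil$.

### 4.1 Expected Fixpoints

For a finite nonempty set $Q\subseteq[0,1]$, we define a partition $\mathcal P(Q)$ into intervals, which we call *cells*. Start with $[0,1]$, and keep halving any interval $I$ that satisfies both $|I|>2^{-n_0}$ and $\operatorname{dist}(I,Q)<R|I|$. At most $(2R+2)|Q|$ intervals of each length are halved, so there are $O(|Q|RN)$ cells.

Let $V(Q)$ be the space of continuous functions on $[0,1]$ that are polynomials of degree less than $N$ on each cell.

**Definition 4.1.** A finitely supported distribution $\mu$ on $[0,1]^d$ is an *expected fixpoint* for $Q_1,\dots,Q_d$ if
$$\big|\mathbb E_{x\sim\mu}[g_i(x)P(x_i)]\big|\le2^{-N}\|P\|_\infty\qquad\text{for all }i\in[d]\text{ and all }P\in V(Q_i).$$

The following lemma adapts the algorithm of [DFZ26]. It does not use the contraction property.

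**Lemma 4.2.** *Suppose that each $\mathcal P(Q_i)$ has at most $m\le2^{O(N)}$ cells. Then an expected fixpoint can be computed deterministically with $O(dmN^2)$ queries and $\operatorname{poly}(d,m,N)$ arithmetic operations. It is supported on the query points, and these lie in $G^d_b$ for some $b=O(N)$.*

*Proof.* We use the following basis of $V(Q_i)$. It contains the piecewise linear hat functions of the cell endpoints. For each cell, it also contains the functions $\tau^j(1-\tau)$ for $1\le j\le N-2$, where $\tau\in[0,1]$ is the affine coordinate of the cell, extended by zero. All basis functions are bounded by $1$ and are $N2^{n_0}$-Lipschitz.

Every $P\in V(Q_i)$ has coefficients at most $2\cdot11^N\|P\|_\infty$ in this basis. Indeed, by Lagrange interpolation at equidistant points, a polynomial of degree at most $n=N-1$ that is bounded by $1$ on $[0,1]$ has monomial coefficients of total absolute value at most
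$$\sum_{j=0}^n\frac{(2n)^n}{j!\,(n-j)!}=\frac{(4n)^n}{n!}\le11^N .$$
On each cell, apply this bound to $P$ minus its linear interpolant. The coefficients of the functions $\tau^j(1-\tau)$ are partial sums of the monomial coefficients of this difference.

Let $u(x)\in[-1,1]^D$, with $D\le dmN$, be the vector of all numbers $g_i(x)\chi(x_i)$, where $i\in[d]$ and $\chi$ is a basis function of $V(Q_i)$. Put $\eta=2^{-6N}$. Since $18\cdot11^N\eta\le2^{-N}$, it suffices to find $\mu$ with $\|\mathbb E_\mu u\|_1\le9\eta$.

Any $z\in[-1,1]^D$ defines functions $P_i\in V(Q_i)$ with $\langle z,u(x)\rangle=\sum_ig_i(x)P_i(x_i)$. We choose a point $x$ for $z$ coordinate by coordinate.

- If $P_i(0)\ge0$, set $x_i=0$. Then $g_i(x)\le0$.
- Otherwise, if $P_i(1)\le0$, set $x_i=1$. Then $g_i(x)\ge0$.
- Otherwise, $P_i$ changes sign, and $O(N)$ bisection steps give $x_i$ with $|P_i(x_i)|\le\eta/d$.

This ensures $\langle z,u(x)\rangle\le\eta$. With one query, we obtain a vector $\tilde u\in[-1,1]^D$ with $O(N)$-bit entries and $\|\tilde u-u(x)\|_1\le\eta$. It satisfies $\langle z,\tilde u\rangle\le2\eta$. If $\tilde u=0$, we return the point mass at $x$.

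Run the algorithm of Theorem 2.3 with $r=\eta/D$. Reject a proposed point outside $[-1,1]^D$ with a facet inequality. Reject any other proposed point $z$ with the inequality $\langle\,\cdot\,,\tilde u\rangle\ge3\eta$. The algorithm stops after $O(DN)$ calls, having seen vectors $\tilde u_1,\tilde u_2,\dots$. All our answers are valid for the set
$$\mathcal K=\{z\in[-1,1]^D:\langle z,\tilde u_j\rangle\ge3\eta\text{ for all }j\},$$
so $\mathcal K$ contains no ball of radius $r$.

If some $z\in[-1,1]^D$ satisfied $\langle z,\tilde u_j\rangle>8\eta$ for all $j$, then the ball of radius $r$ around $z/2$ would lie in $\mathcal K$. So there is no such $z$. By the minimax theorem, some convex combination of the $\tilde u_j$ has $\ell_1$-norm at most $8\eta$. We find it by solving a linear program of polynomial bit size. Its weights on the query points define $\mu$. ∎

### 4.2 The Algorithm

The *quantiles* of a finitely supported distribution $\nu$ on $[0,1]$ are the points $\min\{y:\nu([0,y])\ge j/16\}$ for $j=1,\dots,15$. An interval that contains no quantile has $\nu$-measure at most $\frac1{16}$.

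Our algorithm proceeds as follows.

1. Let $\mu_0$ be the point mass at the origin.
2. For $j=1,\dots,k$, let $Q_{j,i}$ consist of the quantiles of the $i$-th marginals of all of $\mu_0,\dots,\mu_{j-1}$. Compute an expected fixpoint $\mu_j$ for $Q_{j,1},\dots,Q_{j,d}$.
3. Output the mean of $\mu_k$.

**Lemma 4.3.** *If $f$ is $\lambda$-contracting with fixpoint $x^\star$, then*
$$\mathbb E_{x\sim\mu_k}\|x-x^\star\|_p^p=O\Big(\frac{d\,N^{p-1}\,2^{-N}}{1-\lambda}\Big).$$

*Proof.* Consider the network $T$ with positions in $[0,1]^d$. Place $t^\star$ at $x^\star$. Place each terminal of depth $s$ according to $\mu_{k-s}$, independently of the other terminals and of the compliances. We bound the expectation of the right-hand side of Lemma 3.2. The terminal $t^\star$ contributes nothing, since $g(x^\star)=0$.

Let $t$ be a terminal of depth $s\le N$, and put $j=k-s$. The $i$-th coordinate of $\hat\Phi_t$ depends on $y_t$ only through the $i$-th coordinate of $y_t$. By independence,
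$$\mathbb E\langle g(y_t),\hat\Phi_t\rangle=\sum_{i=1}^d\mathbb E_{x\sim\mu_j}[g_i(x)F_i(x_i)],$$
where $F_i$ is the function of Theorem 3.8 for coordinate $i$. We have $|F_i|\le1$. By Lemma 3.4, $F_i$ is $\alpha$-Hölder with constant $O(1)$.

We claim that on each cell $I$ of $\mathcal P(Q_{j,i})$, the function $F_i$ is within $O(2^{-N})$ of a polynomial of degree less than $N$. If $|I|\le2^{-n_0}$, then a constant polynomial works, by Hölder continuity.

Otherwise, we have $\operatorname{dist}(I,Q_{j,i})\ge R|I|$. The points at distance less than $R|I|$ from $I$ then form an interval that contains no quantile of the $i$-th marginal of any of $\mu_0,\dots,\mu_{j-1}$. Every terminal of depth greater than $s$ is drawn from one of these distributions. So Theorem 3.8 applies, and the claim follows.

Add an affine function to each of these polynomials so that it agrees with $F_i$ at both endpoints of its cell. This at most doubles the error, and it yields $P\in V(Q_{j,i})$ with $\|F_i-P\|_\infty=O(2^{-N})$. Since $\mu_j$ is an expected fixpoint and $|g_i|\le1$, we conclude that
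$$\mathbb E\langle g(y_t),\Phi_t\rangle\le B^{s(1-p)}\cdot O(d\,2^{-N}).$$

For a terminal of depth $s>N$, we use the trivial bound $\langle g(y_t),\Phi_t\rangle\le B^{s(1-p)}d$. There are $L^s$ terminals of depth $s$, and $LB^{1-p}\le\frac12$. Thus Lemma 3.2 gives
$$(1-\lambda)\,\mathbb E[\mathcal E]\le\sum_{s\le N}2^{-s}\cdot O(d\,2^{-N})+\sum_{s>N}2^{-s}d=O(d\,2^{-N}).$$

The strand of depth $0$ joins a sample $x\sim\mu_k$ to $x^\star$ by $L+1$ edges, each of compliance at most $2$. By the triangle inequality and convexity, $\|x-x^\star\|_p^p\le(2L+2)^{p-1}\mathcal E$. Taking expectations completes the proof. ∎

We can now prove our main result.

**Theorem 4.4.** *Fix $p\in(1,\infty)$, and let $c(p)=10+2\lceil5/\alpha\rceil$. There is a deterministic algorithm that, given $\varepsilon\in(0,\frac12]$ and query access to an $\ell_p$-nonexpansive map $f:[0,1]^d\to[0,1]^d$, finds an $\varepsilon$-approximate fixpoint of $f$. It uses $O(d\log^{c(p)}\frac d\varepsilon)$ queries and $\operatorname{poly}(d,\log\frac1\varepsilon)$ arithmetic operations.*

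*Proof.* As in [CLY25, DFZ26], we first damp the map. Let $\lambda=1-\frac\varepsilon{2d}$. The map $f'=\lambda f$ sends the cube to itself, is $\lambda$-contracting, and satisfies $\|f(x)-f'(x)\|_p\le\varepsilon/2$ for all $x$. Let $x^\star$ be its fixpoint. Every $x$ with $\|x-x^\star\|_p\le\varepsilon/4$ satisfies $\|f'(x)-x\|_p\le\varepsilon/2$, and is therefore an $\varepsilon$-approximate fixpoint of $f$.

Run the algorithm on $f'$ with $N=\lceil C\log_2\frac d\varepsilon\rceil$, where $C$ is a sufficiently large constant depending on $p$. Then the bound in Lemma 4.3 is at most $(\varepsilon/8)^p$. By Jensen's inequality, the output has distance at most $\varepsilon/8$ from $x^\star$.

Each set $Q_{j,i}$ has at most $15k=O(N)$ elements, so each partition has $m=O(N^2R)$ cells. By Lemma 4.2, the $k$ rounds make
$$O(k\cdot dmN^2)=O(dN^5R)=O\big(dN^{c(p)}\big)$$
queries in total, and they use $\operatorname{poly}(d,N)$ arithmetic operations. ∎

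### 4.3 Rounding to the Grid and Bit Complexity

**Corollary 4.5.** *There is $b=O(\log\frac d\varepsilon)$ such that the algorithm of Theorem 4.4 can keep all queries and its output in $G^d_b$, while reading only $O(\log\frac d\varepsilon)$ bits of each coordinate of each answer. Moreover, for rational $\varepsilon$, the problem can be solved in polynomial time by an oracle Turing machine.*

*Proof.* The queries lie on such a grid by Lemma 4.2. Computing the vectors $\tilde u$ in its proof requires only $O(N)$ bits of each coordinate of $f(x)$. For $2^{-b}\le\frac\varepsilon{8d}$, rounding the output to the grid moves it by at most $\varepsilon/8$, so it stays within $\varepsilon/4$ of $x^\star$.

For the last claim, replace Vaidya's algorithm by the ellipsoid method, at the price of a larger polynomial number of queries. All other steps use rational arithmetic or linear programming. A round depends on the earlier rounds only through their quantiles, which are coordinates of grid points. Hence bit lengths do not grow from round to round. ∎

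## A More on $\ell_p$-Networks

This appendix proves the three lemmas of Section 3.2. All positions are one-dimensional.

### A.1 Stretches of Single Edges

*Proof of Lemma 3.4.* Let $e=(v,w)$, and hold $v$ at $x$. We use induction on the size of $T_e$. If $w$ is a terminal, the claim is clear.

Otherwise, let $e_1$ and $e_2$ be the other two edges leaving $w$. Balance at $w$ says that $x=y_w+h(y_w)$, where
$$h(y)=c_e\,\psi\Big(\varphi\big(S_{e_1}(y)/B^{s(e_1)}\big)+\varphi\big(S_{e_2}(y)/B^{s(e_2)}\big)\Big).$$
By induction, $h$ is nondecreasing. So both $y_w$ and $h(y_w)$ are nondecreasing functions of $x$. Their sum is $x$, so both are $1$-Lipschitz. Finally, $S_e(x)=h(y_w)/\xi_e$ and $\xi_e\ge1$. ∎

*Proof of Lemma 3.5.* The idea is that the attached strands are weak, so their forces barely depend on the compliances of our strand.

Let $v_0,\dots,v_{n+1}$, with $0\le n\le L$, be the part of the strand that lies in $T_e$, so that $e=(v_{n+1},v_n)$. Write $y_j$ for the position of $v_j$ in the equilibrium of $T_e$, with $y_0=a$ and $y_{n+1}=x$. Let $\xi_j$ and $\sigma_j$ belong to the edge $(v_{j+1},v_j)$. In particular, $\sigma_n=S_e(x)$.

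For $1\le j\le n$, let $e_j$ be the third edge at $v_j$, directed away from $v_j$, and put $\kappa_j=S_{e_j}(y_j)/B$. Balance at $v_j$ reads $\varphi(\sigma_j)=\varphi(\sigma_{j-1})+\varphi(\kappa_j)$. Hence
$$\varphi(\sigma_j)=\varphi(\sigma_n)-\sum_{i>j}\varphi(\kappa_i)\qquad\text{and}\qquad x-a=\sum_{j=0}^n\xi_j\sigma_j .\tag{3}$$
We compare these values to the ones defined by
$$\bar\kappa_i=S_{e_i}(x)/B\qquad\text{and}\qquad\varphi(\bar\sigma_j)=-\sum_{i>j}\varphi(\bar\kappa_i).$$
These do not depend on $\xi_0,\dots,\xi_n$. Let $W=\max_j|\sigma_j|$ and $\bar W=\max_j|\bar\sigma_j|$. Put $\theta=2(L+1)/B$, and note that $\theta^\alpha=O(N^{-4})$.

Suppose that $|\sigma_n|\le\delta$. Every $j$ satisfies $|x-y_j|\le2(L+1)W=\theta BW$. For $j=0$, the assumption $|x-a|\ge B\delta$ then gives $W>0$ and $|\sigma_n|\le\delta\le\theta W$. For $j\ge1$, Lemma 3.4 gives $|\kappa_j-\bar\kappa_j|\le\theta W$, and balance gives $|\kappa_j|\le\psi(2)W$.

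Divide all these quantities by $W$, so that they lie in a bounded interval. By (3), the difference $|\varphi(\sigma_j/W)-\varphi(\bar\sigma_j/W)|$ is $O(N\theta)$ if $p\ge2$, and $O(N\theta^\alpha)$ if $p\le2$. In the first case $\psi$ is $\alpha$-Hölder on bounded intervals, and in the second case it is Lipschitz on bounded intervals. Either way,
$$|\sigma_j-\bar\sigma_j|=O(N\theta^\alpha)\,W=O(N^{-3})\,W\qquad\text{for all }j.$$
In particular, $\bar W\ge W/2>0$. Using (3) again, we get
$$\Big|\sum_{j=0}^n\xi_j\bar\sigma_j-(x-a)\Big|=O(N^{-2})\,\bar W .\tag{4}$$

So if $\bar W=0$, the event $|\sigma_n|\le\delta$ is impossible. Otherwise, choose $j$ with $|\bar\sigma_j|=\bar W$, and condition on all $\xi_i$ with $i\ne j$. Then (4) confines $\xi_j$ to an interval of length $O(N^{-2})$. Since $\varrho\le2N+3$, this has probability $O(1/N)$, which is at most $\frac1{16}$ for large $N$. ∎

### A.2 The Size of the Cluster

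*Proof of Lemma 3.6.* With all edges directed away from $t$, every hub has one parent and two children. Suppose that $|K|>2N$, and choose a rooted subset $K'\subseteq K$ of size $2N+1$. In a binary tree with $2N+1$ vertices, at most $N+1$ vertices have no child. So the hubs of $K'$ that have a child in $K'$ form a rooted set of size at least $N$. Let $A$ be a rooted subset of it of size exactly $N$.

Each hub $v\in A$ is incident to two short edges. The depths of the three edges at $v$ differ by at most one. By balance, the third edge therefore has stretch at most $\psi(2)B\delta$ in absolute value. Moreover, $v$ is joined to $t$ by at most $N$ short edges, so $|y_v-x|\le2N\delta$. By Lemma 3.4, all $N+1$ edges $e$ that leave $A\cup\{t\}$ satisfy
$$|S_e(x)|\le\psi(2)B\delta+2N\delta=\delta'.\tag{5}$$

Now fix any rooted set $A$ of size $N$. Since $N<L$, exactly one of the edges leaving $A\cup\{t\}$ lies on the strand of $t$. Each of the other $N$ edges lies on a strand of depth greater than $s$, and it is directed towards the terminal of that strand.

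Consider one of these $N$ edges. By assumption, the terminal of its strand has distance less than $B\delta'$ from $x$ with probability at most $\frac1{16}$. By Lemma 3.5, the edge thus satisfies (5) with probability at most $\frac1{16}+\frac1{16}=\frac18$.

The subtrees $T_e$ of these $N$ edges share no edge and no terminal of $T$, so the $N$ events are independent. A union bound over the at most $4^N$ choices of $A$ gives $\Pr[\,|K|>2N\,]\le4^N8^{-N}=2^{-N}$. ∎
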